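\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Len}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Dimension-free length bounds on geodesic loops]{Dimension-free growth of the lengths of geodesic loops, and its failure for geodesic segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that at every point of a Riemannian $n$-sphere of diameter $d$, the $k^\text{th}$-shortest geodesic loop has length at most $4(k+n)d$. A similar bound holds on projective spaces, and on every closed manifold at points that are not self-conjugate. For distinct endpoints, the rate of growth in $k$ must depend on the dimension: we construct Riemannian $n$-spheres on which the $k^\text{th}$-shortest geodesic between two points has length at least $\frac{\pi}{8}\sqrt n\,(k-1)d$ for every $k$. Thus the growth rate conjectured by A.~Nabutovsky and R.~Rotman is correct up to an absolute constant for these loops, but not for segments.
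\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ and diameter $d$. By a theorem of J.-P.~Serre, there are infinitely many geodesics from any $p\in M$ to any $q\in M$ \cite{Serre}. Let $L_k(p,q)$ be the infimum of those $T$ for which at least $k$ of them have length at most $T$. Here geodesics are maps $[0,1]\to M$. So when $p=q$, the constant loop is counted, and a non-constant loop is distinct from its reversal.

On a round sphere $L_k(p,q)\le kd$, whatever the dimension. A.~Nabutovsky and R.~Rotman conjectured that the same inequality holds on every closed Riemannian manifold \cite[Conjecture~1]{NR07}. F.~Balacheff, C.~Croke and M.~Katz found that it fails for $k=2$ and $p=q$ on certain Zoll metrics close to the round 2-sphere \cite{BCK}. Their examples do not address the growth rate that the conjecture predicts, which leaves the following weak form of it open.

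\begin{quote}
\emph{Is there an absolute constant $A$ such that $L_k(p,q)\le(Ak+C)d$ for all $k$, where $C$ depends only on the topology of $M$?}
\end{quote}

The general bound $L_k(p,q)\le4nk^2d$ was proven in \cite{NR13}. We show that the answer to the question depends on whether the endpoints coincide. Say that $M$ has \emph{rank one type} if its universal cover $\widetilde M$ is compact and the algebra $H^*(\widetilde M;\F)$ is generated by one element. Spheres, spherical space forms and all projective spaces have rank one type.

\begin{theorem}[Main Result]\label{thm:Main}
Let $M$ be a closed connected Riemannian $n$-manifold of diameter $d$, where $n\ge2$. Let $p\in M$ and $k\ge1$.
\begin{enumerate}
\item[(a)] If $\widetilde M$ is a sphere, or more generally a mod $2$ homology $n$-sphere, then
\[L_k(p,p)\le4(k+n)d.\]
\item[(b)] If $M$ has rank one type, then $L_k(p,p)\le(5k+6n)d$.
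\item[(c)] If $M$ does not have rank one type, and $q\in M$ is not conjugate to $p$ along any geodesic, then $L_k(p,q)\le(4k+C)d$. Here $q$ may equal $p$, and $C$ depends only on the homotopy type of $M$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) make no assumption on the metric or on the point. Among non-conjugate pairs, the only case that Theorem~\ref{thm:Main} leaves out is that of two distinct points on a manifold of rank one type. In that case the answer is negative.

\begin{theorem}\label{thm:Example}
For every $n\ge2$ there are a smooth Riemannian metric on $\Sp^n$, of diameter $d$, and non-conjugate points $p\ne q$ such that
\[L_k(p,q)\ge\frac{\pi}{8}\sqrt n\,(k-1)\,d\qquad\text{for all }k\ge1.\]
Moreover, every non-constant geodesic loop at $p$ is longer than $\frac\pi4\sqrt n\,d$.
\end{theorem}

In particular, for $n\ge26$ a single metric violates the conjectured bound $kd$ for all $k\ge2$ at once. The last assertion shows that the additive term in Theorem~\ref{thm:Main}(a) has to grow with $n$.

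Two matters are not settled here. We do not know whether the non-conjugacy hypothesis in Theorem~\ref{thm:Main}(c) can be removed, or whether $\sqrt n$ is the worst possible order in Theorem~\ref{thm:Example} (see Remark~\ref{rem:Slope}).

\subsection{Notation}

All paths are rectifiable and parametrized on $[0,1]$ with constant speed, unless stated otherwise. We write $\ell(\alpha)$ for the length of $\alpha$, $\overline\alpha$ for its reversal, and $\alpha*\alpha'$ for a concatenation. Spaces of paths carry the metric
\[\sup_\tau\dist(\alpha(\tau),\alpha'(\tau))+|\ell(\alpha)-\ell(\alpha')|.\]
Length, reversal, concatenation and restriction to subintervals are then continuous. Approximation by broken geodesics shows that these spaces are weakly equivalent to the usual spaces of continuous paths.

The space of paths starting at $p$ is $P$, and $\Omega\subset P$ consists of those ending at $q$. We put $\Omega^t=\{\alpha\in\Omega:\ell(\alpha)\le t\}$. The lengths of the geodesics in $\Omega$ form a closed set $\Len\subset[0,\infty)$. When $p=q$, the constant loop is $\bullet$ and its component is $\Omega_0$. Homology has coefficients in $\F$.

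\subsection{Prior work}

A.~Schwarz bounded $L_k(p,q)$ linearly in $k$, with a coefficient that depends on the metric \cite{Schwarz}. His method is to represent homology classes of $\Omega$ by short paths and then apply Morse and Lyusternik--Schnirelmann theory. The diameter alone does not control the lengths that are needed, even on the 2-sphere \cite{Liokumovich}.

Nabutovsky and Rotman overcame this with an alternative \cite{NR13}: either the length functional has $k$ short local minima, or $m$-dimensional families of paths can be shortened to a length of order $kmd$. Taking $m$ of order $nk$ leads to their bound $4nk^2d$. On 2-spheres they obtained the linear bounds $20kd$ for loops \cite{NRloops} and $22kd$ for segments \cite{NRsegments}. H.~Y.~Cheng lowered these to $6kd$ and $8kd$, in part by applying the pigeonhole principle to the gaps in the set of lengths \cite{Cheng}. In higher dimensions, linear bounds have been proven under curvature hypotheses \cite{BCRS,Rotman}, with coefficients that depend on $n$.

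\subsection{Novel contributions}

\subsubsection*{Spending one gap on each dimension}

We replace the product $km$ in the above alternative by a sum.

\begin{theorem}\label{thm:Alternative}
Let $p,q\in M$, $k\ge1$ and $m\ge0$. Then at least one of the following holds.
\begin{itemize}
\item The set $\Len$ has at least $k$ elements in $(0,2(k+m+1)d)$.
\item There is $t<2(k+m)d$, with $t\notin\Len$, such that every map from a finite simplicial complex of dimension at most $m$ to $\Omega$ is homotopic to a map into $\Omega^t$.
\end{itemize}
\end{theorem}

As in \cite{NR13}, we travel along a family of long paths and repeatedly shorten the part already traversed, one skeleton of the parameter space at a time. The difference lies in how the shortening is done. If $\Len$ is sparse then it has many gaps of length $2d$, and we shorten the paths over the $i$-skeleton by pushing them across the $i^\text{th}$ gap.

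\subsubsection*{Finding $n$ loops from one homology class}

The homology of the loop space of $\Sp^n$ has only one class in every $n-1$ degrees. Therefore Theorem~\ref{thm:Alternative} by itself yields a growth rate of order $n$. When $p=q$, we recover the lost factor from the symmetry $\alpha\mapsto\overline\alpha$. (Reversal is a classical source of multiplicity for orthogonal geodesic chords \cite{Bos}.) An \emph{unoriented loop} will mean a pair $\{\gamma,\overline\gamma\}$, where $\gamma$ is a non-constant geodesic loop at $p$.

\begin{proposition}\label{prop:Loops}
Let $M$ have rank one type and let $p=q$. There is a class $u\in H_\beta(\Omega_0)$, with $n-1\le\beta\le3n/2$, that has the following property. If the Pontryagin powers $u,u^2,\dots,u^K$ are represented by maps of closed manifolds into $\Omega^t\cap\Omega_0$, and $T>2t$, then there are at least $nK$ unoriented loops of length less than $T$. If $\widetilde M$ is a mod $2$ homology $n$-sphere, then $\beta=n-1$.
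\end{proposition}

\subsubsection*{Collapsing the boundary of a body of constant width}

The positive orthant of the unit $n$-sphere has constant width $\pi/2$ \cite{LM}, while its inradius is less than $1/\sqrt n$. To prove Theorem~\ref{thm:Example}, we replace it by a smooth domain whose normal chords all have the same length and are orthogonal to the boundary at both ends. We then shrink the boundary to a point across a thin collar. Modifying a metric in a collar while keeping its radial geodesics is a standard device; compare \cite[Appendix~C]{Besse}.

\subsection{Organizational structure}

Theorem~\ref{thm:Alternative} is proven in Section~\ref{sec:Gaps}, and Proposition~\ref{prop:Loops} in Section~\ref{sec:Reversal}. Section~\ref{sec:Example} contains the construction for Theorem~\ref{thm:Example} and can be read independently. Section~\ref{sec:Proof} treats the manifolds that do not have rank one type and completes the proof of Theorem~\ref{thm:Main}.

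\section{Many geodesics or short families of paths}\label{sec:Gaps}

We first record the form of Birkhoff curve shortening that we need.

\begin{lemma}\label{lem:Birkhoff}
Suppose that $0\le a<b$ and $[a,b]\cap\Len=\emptyset$. Then there is a homotopy $R_\theta:\Omega^b\to\Omega^b$, $\theta\in[0,1]$, such that $R_0$ is the identity, $\ell(R_\theta\alpha)\le\ell(\alpha)$, and $R_1(\Omega^b)\subset\Omega^a$.
\end{lemma}

\begin{proof}
Fix an integer $N>b/\inj(M)$. Given $\alpha\in\Omega^b$, cut it at the times $i/N$, replace each arc by the minimizing geodesic with the same ends, and reparametrize. Repeat this with the times $(2i+1)/2N$, and call the result $B\alpha$. Replacing growing portions of the arcs gives a homotopy from the identity to $B$ in which no path is longer than the original.

If $\ell(B\alpha)=\ell(\alpha)$, then neither step changes $\alpha$, so $\alpha$ is a geodesic. The image of $B$ lies in a compact set of broken geodesics in $\Omega^b$. On the part of this set where $\ell\ge a$, the continuous function $\ell-\ell\circ B$ is positive, so it is bounded away from zero. Hence some iterate of $B$ maps $\Omega^b$ into $\Omega^a$.
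\end{proof}

A gap in $\Len$ also lets us shorten paths that do not end at $q$, provided that their endpoints lie in a small ball.

\begin{lemma}\label{lem:Local}
Let $0<\eta<\inj(M)$, $\rho=d+\eta$ and $t\ge0$, and suppose that $[t,t+2\rho+2\eta]$ is disjoint from $\Len$. Let $Q\subset P$ consist of the paths of length at most $t+\rho+2\eta$ that end in a given ball of radius $\eta$. Then there is an endpoint-fixing homotopy $\Gamma_\theta:Q\to P$, starting at the inclusion, such that
\[\ell(\Gamma_\theta\alpha)\le\ell(\alpha)+2\rho\qquad\text{and}\qquad\ell(\Gamma_1\alpha)\le t+\rho.\]
\end{lemma}

\begin{proof}
For $y$ in the ball, let $\sigma_y$ be the minimizing geodesic from $y$ to the center, followed by a fixed minimizing geodesic from the center to $q$. It depends continuously on $y$ and has length at most $\rho$.

Let $\alpha\in Q$ end at $y$. First deform $\alpha$ to $\alpha*\sigma_y*\overline{\sigma_y}$, by appending a growing initial arc of $\sigma_y$ and its reversal. The path $\alpha*\sigma_y$ lies in $\Omega^{t+2\rho+2\eta}$. So we may continue through the paths $R_\theta(\alpha*\sigma_y)*\overline{\sigma_y}$, where $R_\theta$ comes from Lemma~\ref{lem:Birkhoff}. Both estimates follow.
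\end{proof}

Patching these homotopies together lengthens some paths by up to $2\rho$. The next proposition absorbs this loss in the following gap.

\begin{proposition}\label{prop:Gaps}
Let $0\le t_0<\dots<t_m$. Suppose that the intervals $[t_i,t_i+2d]$ are disjoint from each other and from $\Len$. If $X$ is a finite simplicial complex of dimension at most $m$, then every map $f:X\to\Omega$ is homotopic to a map into $\Omega^{t_m}$.
\end{proposition}

\begin{proof}
Choose $0<\eta<\inj(M)$ so small that, with $\rho=d+\eta$, the intervals $[t_i,t_i+2\rho+2\eta]$ are still disjoint from each other and from $\Len$. Put $a_i=t_i+\rho$. Then
\begin{equation}\label{eq:Spacing}
a_i+2\rho+2\eta\le a_{i+1}.
\end{equation}
Choose times $0=\tau_0<\dots<\tau_J=1$ such that every arc $f(x)|_{[\tau_{j-1},\tau_j]}$ has length at most $\eta$. Define $h_j:X\to M$ by $h_j(x)=f(x)(\tau_j)$. Subdivide $X$ until each $h_j$ sends the open star of each simplex into a ball of radius $\eta$. Let $X^i$ be the $i$-skeleton.

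A \emph{lift} of $h_j$ is a map $s:X\to P$ such that $s(x)$ ends at $h_j(x)$. Call it \emph{short} if $\ell\circ s\le a_i$ on $X^i$ for every $i$. We claim that for each $j$, the lift $x\mapsto f(x)|_{[0,\tau_j]}$ is homotopic through lifts of $h_j$ to a short lift $s_j$.

For $j=0$ the lift is constant, hence short. Given $s_{j-1}$, put $s(x)=s_{j-1}(x)*f(x)|_{[\tau_{j-1},\tau_j]}$. This lift of $h_j$ is in the right homotopy class, and it satisfies the case $i=0$ of the condition
\begin{equation}\tag{$*_i$}
\ell\circ s\le a_l\ \text{ on }X^l\text{ for }l<i,\qquad
\ell\circ s\le a_l+\eta\ \text{ on }X^l\text{ for }i\le l\le m.
\end{equation}
Since $(*_{m+1})$ says that $s$ is short, it suffices to deform a lift satisfying $(*_i)$ to one satisfying $(*_{i+1})$.

For each $i$-simplex $\Delta$ let
\[Z_\Delta=\{x\in\Delta:\ell(s(x))\ge a_{i-1}+\eta\},\]
with the convention that $Z_\Delta=\Delta$ if $i=0$. By $(*_i)$, this is a compact subset of the interior of $\Delta$. Choose pairwise disjoint open sets $U_\Delta\supset Z_\Delta$ in $X$, such that $U_\Delta$ lies in the open star of $\Delta$ and $\ell\circ s<a_i+2\eta$ on $U_\Delta$. Choose continuous functions $\chi_\Delta:X\to[0,1]$ that equal $1$ on $Z_\Delta$ and have compact support in $U_\Delta$.

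Lemma~\ref{lem:Local}, with $t=t_i$, applies to the paths $s(x)$ for $x\in U_\Delta$. On each $U_\Delta$, replace $s(x)$ by $\Gamma_{\chi_\Delta(x)}(s(x))$. Scaling the functions $\chi_\Delta$ shows that the new lift is homotopic to the old one through lifts. Its lengths are bounded as follows, using \eqref{eq:Spacing}.
\begin{itemize}
\item Nothing changes on $X^{i-1}$, because $U_\Delta$ meets $X^i$ only in the interior of $\Delta$.
\item On $Z_\Delta$, the new length is at most $t_i+\rho=a_i$.
\item On $\Delta\setminus Z_\Delta$, it is at most $a_{i-1}+\eta+2\rho\le a_i$.
\item At any other point where the lift changes, it is at most $a_i+2\eta+2\rho\le a_{i+1}$. Such points lie outside $X^i$.
\end{itemize}
Thus $(*_{i+1})$ holds, and the claim follows.

For $j=J$, the claim says that $f$ is homotopic in $\Omega$ to a map into $\Omega^{a_m}$. Since $[t_m,a_m]$ is disjoint from $\Len$, Lemma~\ref{lem:Birkhoff} moves this map into $\Omega^{t_m}$.
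\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Alternative}]
Suppose that the first alternative fails. Then $\Len$ cuts $(0,2(k+m+1)d)$ into at most $k$ open intervals. An open interval of length $g$ contains $\lceil g/2d\rceil-1\ge g/2d-1$ disjoint closed intervals of length $2d$. Summing, we find at least $(k+m+1)-k=m+1$ disjoint closed intervals of length $2d$ that miss $\Len$. Their left endpoints are less than $2(k+m)d$, so Proposition~\ref{prop:Gaps} gives the second alternative.
\end{proof}

\section{Reversal of loops and the proof of Proposition~\ref{prop:Loops}}\label{sec:Reversal}

Throughout this section $p=q$ and $M$ has rank one type. Lifting loops identifies $\Omega_0$ with the loop space of $\widetilde M$.

\subsection{Towers in equivariant homology}

The following computation is standard.

\begin{lemma}\label{lem:Homology}
Each $H_j(\Omega_0)$ has dimension at most one. There is a class $u\in H_\beta(\Omega_0)$, with $n-1\le\beta\le3n/2$, such that for all $K\ge1$ we have $u^K\ne0$ and
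\[H_j(\Omega_0)=0\qquad\text{for }K\beta-(n-1)<j<K\beta.\]
If $\widetilde M$ is a mod $2$ homology $n$-sphere, then $\beta=n-1$.
\end{lemma}

\begin{proof}
Write $H^*(\widetilde M)=\F[x]/(x^{h+1})$, where $x$ has degree $e\ge2$ and $n=he$. The Eilenberg--Moore spectral sequence is a spectral sequence of algebras from $\Ext_{H^*(\widetilde M)}(\F,\F)$ to $H_*(\Omega_0)$ \cite{McClearyBook}. Its differentials lower the total degree by $1$ and raise the $\Ext$-degree by at least $2$.

If $h=1$, the initial term is $\F[u]$, where $u$ has $\Ext$-degree $1$ and total degree $\beta=n-1$. If $h\ge2$, it is $\F[u]\otimes\F[v]/(v^2)$. Here $v$ has $\Ext$-degree $1$ and total degree $e-1$, while $u$ has $\Ext$-degree $2$ and total degree $\beta=n+e-2\le3n/2$. In both cases the differentials of the generators vanish for degree reasons, so the spectral sequence collapses. In the second case, the last nonzero group below degree $K\beta$ is in degree $(K-1)\beta+e-1=K\beta-(n-1)$.
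\end{proof}

The group $G$ of order two acts on $\Omega$ by reversal. For a $G$-pair, let $H^G_*$ denote the homology of its Borel construction. The associated double cover gives a natural exact sequence
\begin{equation}\label{eq:Gysin}
H^G_j\xrightarrow{\ \tr\ }H_j\longrightarrow H^G_j\xrightarrow{\ w\ }H^G_{j-1},
\end{equation}
in which $\tr$ is the transfer and $w$ is the cap product with the class of the cover. In particular, \emph{$w$ is injective in every degree in which $\tr$ is surjective}.

\begin{lemma}\label{lem:Tower}
Suppose that $u^K$ is represented by a map $f:Y\to\Omega^t\cap\Omega_0$ from a closed smooth manifold. Then the image of $H^G_{2K\beta}(\Omega^{2t},\bullet)$ in $H^G_{2K\beta}(\Omega,\bullet)$ contains a class $z_K$ with $w^{n-1}z_K\ne0$.
\end{lemma}

\begin{proof}
Let $G$ exchange the factors of $Y\times Y$, and let $D$ be the diagonal. Consider the equivariant map
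\[F:Y\times Y\to\Omega^{2t}\cap\Omega_0,\qquad F(y,y')=f(y)*\overline{f(y')}.\]
Reversal acts trivially on $H_*(\Omega_0)$, since each group has at most one nonzero element. Therefore $F_*[Y\times Y]=u^{2K}$.

The complement of an invariant open tubular neighborhood of $D$ is a compact manifold with boundary on which $G$ acts freely. By excision, the fundamental class of its quotient defines a class $\zeta\in H^G_{2K\beta}(Y\times Y,D)$ whose transfer is the image of $[Y\times Y]$.

The map $F$ sends $D$ into the fixed set of $G$, which consists of the loops $\alpha*\overline\alpha$. Shrinking $\alpha$ along itself contracts this set to $\bullet$ without increasing lengths. So homology relative to the fixed set agrees with homology relative to $\bullet$, both equivariantly and non-equivariantly, and at every length. Hence $F_*\zeta$ defines a class $z_K\in H^G_{2K\beta}(\Omega_0,\bullet)$ that comes from $\Omega^{2t}$ and satisfies $\tr z_K=u^{2K}$.

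Now apply \eqref{eq:Gysin} to $(\Omega_0,\bullet)$. The transfer is surjective in degree $2K\beta$, where $u^{2K}$ spans its target. It is also surjective in the next $n-2$ lower degrees, where its target vanishes by Lemma~\ref{lem:Homology}. Thus $w^{n-1}z_K\ne0$. Finally, $H^G_*(\Omega_0,\bullet)$ is a direct summand of $H^G_*(\Omega,\bullet)$.
\end{proof}

\subsection{Distinguishing the critical points}

Classes in the same tower $z_K,wz_K,\dots,w^{n-1}z_K$ will be distinguished by their critical levels, and classes in different towers by their degrees.

We use the finite-dimensional model of \cite[\S16]{Milnor}. Given $T$, fix $N$ with $T/\sqrt N<\inj(M)$. Put $x_0=x_N=p$ and
\[E(x_1,\dots,x_{N-1})=N\sum_{i=1}^N\dist(x_{i-1},x_i)^2,\qquad W=\{E<T^2\}\subset M^{N-1}.\]
The function $E:W\to[0,T^2)$ is smooth, proper and invariant under reversal. Its critical points are the geodesic loops of length less than $T$. The nullity of such a loop is the dimension of the space of Jacobi fields that vanish at both ends, so it is at most $n-1$. The only critical point fixed by $G$ is $\bullet$, because $\gamma=\overline\gamma$ forces $\gamma'(1/2)=0$.

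For $t'<T$, evaluation at the times $i/N$ maps $\Omega^{t'}$ into $\{E\le t'^2\}\subset W$. Joining consecutive points by minimizing geodesics maps $W$ to $\Omega$. Both maps are equivariant. Their composition is equivariantly homotopic to the inclusion, relative to $\bullet$: straighten each arc from its middle outwards.

For an isolated critical point $\gamma$, write
\[C_j(\gamma)=H_j\big(\{E<E(\gamma)\}\cup\{\gamma\},\{E<E(\gamma)\}\big).\]
Suppose that $\gamma$ has index $\lambda$ and nullity $\nu$. By the Gromoll--Meyer shifting theorem \cite{GM} (see also \cite[Chapter~8]{MW}), $C_j(\gamma)$ vanishes unless $\lambda\le j\le\lambda+\nu$. Moreover, if $C_\lambda(\gamma)\ne0$ then all the other groups vanish. As $\nu\le n-1$ and $n\ge2$, it follows that
\begin{equation}\label{eq:Width}
C_i(\gamma)\ne0\ \text{ and }\ C_j(\gamma)\ne0\quad\Longrightarrow\quad|i-j|<n-1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:Loops}]
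We may assume that $E$ has finitely many critical points in $W$. Let the critical values be $0=c_0<c_1<\dots<c_r$, and put $W_l=\{E\le c_l+\epsilon\}$ for a small $\epsilon>0$. The gradient flow retracts $W$ onto $W_r$ and $W_0$ onto $\bullet$, equivariantly. For $l\ge1$, the gradient flow and excision give
\begin{equation}\label{eq:LocalSum}
H^G_j(W_l,W_{l-1})\cong\bigoplus C_j(\gamma),
\end{equation}
with one summand for each unoriented loop at level $c_l$. The operator $w$ vanishes on this group, since the double cover is trivial near a free orbit.

Define the \emph{level} of a nonzero class $\xi\in H^G_j(W,\bullet)$ to be the least $l$ such that $\xi$ is the image of some $\xi'\in H^G_j(W_l,\bullet)$. Then $l\ge1$, and $\xi'$ has nonzero image in \eqref{eq:LocalSum}. So we can assign to $\xi$ an unoriented loop $\{\gamma,\overline\gamma\}$ with $E(\gamma)=c_l$ and $C_j(\gamma)\ne0$. On the other hand, $w\xi'$ has zero image in $H^G_{j-1}(W_l,W_{l-1})$. Hence if $w\xi\ne0$, its level is strictly less than that of $\xi$.

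Since $2t<T$, Lemma~\ref{lem:Tower} provides classes $\xi_a\in H^G_{2a\beta}(W,\bullet)$ for $1\le a\le K$, such that the $nK$ classes
\[w^i\xi_a,\qquad1\le a\le K,\quad0\le i\le n-1,\]
are all nonzero. Two of them with the same $a$ have different levels, so they are assigned different loops. Two of them with different $a$ have degrees that differ by at least $2\beta-(n-1)\ge n-1$, so they are assigned different loops by \eqref{eq:Width}.
\end{proof}

\section{Spheres with few geodesics between two points}\label{sec:Example}

In this section $\Sp^n\subset\R^{n+1}$ is the unit sphere, and
\[r_n=\arcsin\frac1{\sqrt{n+1}}=\arctan\frac1{\sqrt n}<\frac1{\sqrt n}.\]
The points at distance $\pi/4$ from the positive orthant form the zero set of an odd function. Oddness survives convolution, and this lets us smooth the orthant without disturbing its double normals.

\begin{lemma}\label{lem:Domain}
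Let $0<\epsilon<\pi/8$ and $s=\pi/4-\epsilon$. There is a smooth closed disk $U\subset\Sp^n$, with boundary $H$ and inward unit normal $\nu$, such that the great circles $\gamma_x(t)=x\cos t+\nu(x)\sin t$, for $x\in H$, satisfy the following.
\begin{enumerate}
\item $H=-H$ and $\gamma_x(\pi-t)=\gamma_{-x}(t)$. The disk $U$ is star-shaped about a point, and the direction from that point defines an odd diffeomorphism $\mu:H\to\Sp^{n-1}$.
\item For some $s'>s$, the map $(x,t)\mapsto\gamma_x(t)$ is a diffeomorphism from $H\times[0,s')$ onto $\{z\in U:\dist(z,H)<s'\}$, and $\dist(\gamma_x(t),H)=t$ there.
\item If $s<t<\pi-s$, then $\gamma_x(t)\in U$ and $\dist(\gamma_x(t),H)>s$.
\item Every $z\in U$ has $\dist(z,H)\le\pi/2+r_n-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_0(x)=\frac12\sum_ix_i|x_i|$ on $\R^{n+1}$. Its gradient is the vector $|x|$ with coordinates $|x_i|$. This gradient is $1$-Lipschitz and has the same norm as $x$. Put
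\[\psi(x)=\int_{SO(n+1)}\psi_0(Ax)\,\kappa(A)\,dA,\]
where $\kappa$ is a smooth probability density supported near the identity. Then $\psi$ is odd, positively homogeneous of degree $2$ and smooth away from $0$, and $\nabla\psi$ is $1$-Lipschitz. By shrinking the support of $\kappa$, we may take $\psi$ as close to $\psi_0$ in $C^1$ on the unit ball as we wish. Define
\[U=\{\psi\ge0\}\cap\Sp^n,\qquad H=\{\psi=0\}\cap\Sp^n.\]
By Euler's identity, $\nabla\psi$ is tangent to $\Sp^n$ along $H$. Write $\nabla\psi=g\nu$ there, with $g=\|\nabla\psi\|$. Then $g$ is close to $1$ and $\nu(x)$ is close to $|x|$. In particular $H$ is a smooth hypersurface.

(1) Oddness of $\psi$ gives $H=-H$ and $\nu(-x)=\nu(x)$, so $\gamma_x(\pi-t)=\gamma_{-x}(t)$. Let $o=(1,\dots,1)/\sqrt{n+1}$. Since $\nabla\psi_0(x)\cdot o\ge\|x\|/\sqrt{n+1}$, we may assume that $\nabla\psi\cdot o>0$ away from $0$. For each unit vector $v\perp o$, the function $\lambda\mapsto\psi(v+\lambda o)$ therefore has positive derivative. It changes sign, because $\psi(o)>0>\psi(-o)$. So each meridian from $o$ to $-o$ crosses $H$ exactly once, transversally. Thus $U$ is a star-shaped disk, and normalized orthogonal projection to $o^\perp$ is the required map $\mu$.

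(2) Let $x\in H$, $z\in\Sp^n$ and $\lambda>0$. Taylor's inequality at $\lambda x$ gives
\[\psi(z)\ge\lambda g\,\nu\cdot z-\tfrac12\|z-\lambda x\|^2=\lambda(x+g\nu)\cdot z-\tfrac12(1+\lambda^2).\]
Taking $\lambda=1$, we see that $\psi(z)>0$ whenever $(x+g\nu)\cdot z>1$. This inequality describes the open ball of radius $\theta=\arctan g(x)$ about $\gamma_x(\theta)$, which is tangent to $H$ at $x$. Hence for $0\le t<\theta$, the point $x$ is the unique nearest point of $H$ to $\gamma_x(t)$, and $\gamma_x(t)$ is not a focal point. We may assume that $\theta>\pi/4-\epsilon/4$ for all $x$. Then (2) holds with $s'=\pi/4-\epsilon/4$.

(3) Let $O\subset\Sp^n$ be the set of points with nonnegative coordinates. If $\dist(z,O)<\pi/4$, then the squares of the positive coordinates of $z$ add up to more than $1/2$, so $\psi_0(z)>0$. By compactness, we may assume that
\begin{equation}\label{eq:Positive}
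\psi(z)>0\quad\text{whenever }\dist(z,O)\le\pi/4-\epsilon/4.
\end{equation}
For $\pi/4\le t\le3\pi/4$, the vector $x\cos t+|x|\sin t$ has nonnegative coordinates. As $\nu(x)$ is close to $|x|$, we may assume that $\gamma_x(t)$ is within $\epsilon/4$ of $O$ for these $t$. It is then within $3\epsilon/4$ of $O$ for $\pi/4-\epsilon/2\le t\le3\pi/4+\epsilon/2$. For $t$ in this larger range, \eqref{eq:Positive} shows that $\psi>0$ on the closed ball of radius $s$ about $\gamma_x(t)$. The remaining values of $t$ are covered by (1) and (2).

(4) Some coordinate of $z$ satisfies $z_i\le1/\sqrt{n+1}$. So $z$ is within $\pi/2+r_n$ of $-e_i$, where $e_i\in O$ is the corresponding basis vector. By \eqref{eq:Positive} and oddness, $\psi<0$ on the closed ball of radius $s$ about $-e_i$. A shortest arc from $z$ to this ball must therefore meet $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Example}]
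Choose $\epsilon\in(0,\pi/8)$ with $r_n+3\epsilon<1/\sqrt n$, and apply Lemma~\ref{lem:Domain}. In the coordinates $(x,t)$ of part (2), the round metric has the form $dt^2+g_t$.

Remove from $U$ the part where $t<s-\epsilon$, and collapse the hypersurface $t=s-\epsilon$ to a point $p$. On the collar $s-\epsilon<t\le s$, replace the metric by $dt^2+g'_t$. Here $g'_t$ is a smooth family of metrics on $H$ that equals $g_t$ near $t=s$, and equals $(t-s+\epsilon)^2\mu^*g_{\Sp^{n-1}}$ near $t=s-\epsilon$. The result is a smooth Riemannian manifold $M$, flat near $p$. It is diffeomorphic to $\Sp^n$ by part (1).

The $t$-lines in the collar are still unit-speed geodesics. By part (3), the geodesic that leaves $p$ along the line of $x$ follows $\gamma_x$ outside the collar until $t=\pi-s$. By part (1), it then enters the collar along the line of $-x$ and returns to $p$. It closes up smoothly because $\mu$ is odd. Thus every geodesic through $p$ is periodic, and first returns to $p$ at length
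\[L=\pi-2(s-\epsilon)>\pi/2.\]

A shortest round arc from a point of $M\setminus\{p\}$ to $H$ crosses the collar along a $t$-line. By part (4), every point of $M$ is therefore within
\[(\pi/2+r_n-s)-(s-\epsilon)=r_n+3\epsilon\]
of $p$. So $d<2/\sqrt n$, and $L>\frac\pi4\sqrt n\,d$. This proves the assertion about loops.

Let $q$ lie on the line of $x$, at distance $\delta\in(0,\epsilon)$ from $p$. The only geodesics from $p$ that reach $q$ are those leaving along the lines of $x$ and $-x$, and each does so once per period. The geodesics from $p$ to $q$ therefore have lengths
\[\delta,\quad L-\delta,\quad L+\delta,\quad2L-\delta,\quad2L+\delta,\quad\dots,\]
each occurring exactly once. Hence $L_k(p,q)\ge(k-1)L/2\ge\frac\pi8\sqrt n\,(k-1)d$. Finally, $\exp_p((jL\pm\delta)v)=\exp_p(\pm\delta v)$ for all unit vectors $v$, and $\exp_p$ is an embedding on the ball of radius $\epsilon$. So $q$ is not conjugate to $p$.
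\end{proof}

\section{Non-conjugate endpoints and the proof of Theorem~\ref{thm:Main}}\label{sec:Proof}

On the manifolds that remain, the loop space has enough homology that reversal is not needed.

\begin{lemma}\label{lem:Growth}
Let $V$ be a closed simply connected $n$-manifold such that $H^*(V;\F)$ is not generated by one element. Let $b_j$ be the mod $2$ Betti numbers of its loop space, and let $\Sigma(m)=b_0+\dots+b_m$. Then $\Sigma(m)/m\to\infty$.
\end{lemma}

\begin{proof}
We use three known results.
\begin{itemize}
\item For every $j\ge0$, one of $b_{j+1},\dots,b_{j+n-1}$ is nonzero \cite{Serre}.
\item The numbers $b_j$ are unbounded \cite{McCleary}.
\item If $\Sigma$ is bounded by a polynomial, then the homology of the loop space is a finitely generated free module over a polynomial algebra in finitely many variables \cite{FHT}; see \cite[\S4]{JM}.
\end{itemize}

By Borel's structure theorem for Hopf algebras, applied to the cohomology of the loop space, $\sum b_jx^j=\prod_{i\ge1}(1+x^{e_i})$ for some positive integers $e_1\le e_2\le\cdots$. Let $s_i=e_1+\dots+e_i$. The first result gives $e_{i+1}\le s_i+n$, that is, $s_{i+1}+n\le2(s_i+n)$. So $\theta_i=2^i/(s_i+n)$ is non-decreasing. For $s_i\le m<s_{i+1}$ we have $\Sigma(m)\ge2^i\ge\theta_im/2$. It therefore suffices to show that the $\theta_i$ are unbounded.

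Suppose that $\theta_i\le\Theta$ for all $i$. If exactly $i$ of the exponents are at most $m$, then $\Sigma(m)\le2^i\le\Theta(im+n)$. This forces $i=O(\log m)$, so $\Sigma(m)=O(m\log m)$. The polynomial algebra in the third result then has at most one variable. Hence the $b_j$ are bounded, contradicting the second result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose first that $M$ has rank one type and $p=q$. We may assume that $k\ge2$. Put
\[k'=\lfloor k/2\rfloor,\qquad K=\lceil k'/n\rceil,\qquad m=K\beta,\qquad T=4(k'+m)d,\]
where $\beta$ comes from Proposition~\ref{prop:Loops}. We claim that there are $k'$ unoriented loops of length less than $T$.

Apply Theorem~\ref{thm:Alternative} to $k'$ and $m$. The first alternative gives the claim at once, since $2(k'+m+1)d\le T$. Suppose that the second holds. By Thom's theorem \cite{Thom}, every mod $2$ homology class is represented by a map from a closed smooth manifold. The representatives of $u,\dots,u^K$ have dimension at most $m$, so they can be deformed into $\Omega^t$ for some $t<T/2$. Proposition~\ref{prop:Loops} then gives $nK\ge k'$ unoriented loops of length less than $T$.

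Counting both orientations and the constant loop, we obtain $2k'+1\ge k$ geodesics. Hence
\[L_k(p,p)\le T\le4\Big(\frac k2+\beta\Big(\frac k{2n}+1\Big)\Big)d.\]
Part (a) follows from $\beta\le n$, and part (b) from $\beta\le3n/2$.

Now suppose that $M$ does not have rank one type. The group $\pi_1(M,p)$ is generated by loops of length at most $2d$ \cite{Gromov}. If it is infinite, then it has at least $k$ elements of word length at most $k-1$. So at least $k$ components of $\Omega$ contain a path of length at most $(2k-1)d$. Minimizing length in each of them gives $L_k(p,q)\le(2k-1)d$.

If $\pi_1(M,p)$ is finite, then Lemma~\ref{lem:Growth} applies to $V=\widetilde M$, whose loop space is weakly equivalent to each component of $\Omega$. Choose $k_0$, depending only on the homotopy type of $M$, such that $\Sigma(k)\ge k$ for all $k\ge k_0$. For such $k$, apply Theorem~\ref{thm:Alternative} with $m=k$. The first alternative gives $L_k(p,q)\le(4k+2)d$.

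In the second alternative, the homology of $\Omega$ in degrees up to $k$ comes from $\Omega^t$ for some $t<4kd$. It therefore comes from the set $\{E\le t^2\}$ in the model of Section~\ref{sec:Reversal}, now with $x_N=q$. Since $p$ and $q$ are not conjugate, $E$ is a Morse function. The Morse inequalities give at least $\Sigma(k)\ge k$ geodesics of length at most $t$.

Thus $L_k(p,q)\le(4k+2)d$ for all $k\ge k_0$. As $L_k$ is non-decreasing in $k$, part (c) holds with $C=4k_0+2$.
\end{proof}

\begin{remark}\label{rem:Slope}
The result of Serre quoted in Lemma~\ref{lem:Growth} holds for every closed simply connected $n$-manifold, and gives $\Sigma((k-1)(n-1))\ge k$. So the last argument, with $m=(k-1)(n-1)$, bounds $L_k(p,q)$ by $2nkd$ for all non-conjugate pairs. Together with Theorem~\ref{thm:Example}, this places the worst growth rate of $L_k(p,q)/d$ for such pairs between $\frac\pi8\sqrt n$ and $2n$.
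\end{remark}

\end{document}
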